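\documentclass[10pt]{amsart}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathbb H}

\title{Universal triviality of $\CH_0$ for cubic threefolds over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We prove that every smooth cubic threefold over a finite field $k$ of odd characteristic admits a Chow-theoretic decomposition of the diagonal defined over $k$. Mboro had obtained such a decomposition over $\bar k$, assuming the Tate conjecture for divisors on all surfaces over finite fields. Our main step is the strong form of the $2$-adic integral Tate conjecture for one-cycles on abelian varieties over $k$.
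\end{abstract}
\maketitle

\section{Introduction}
Let $X$ be a smooth projective geometrically irreducible variety over a field $k$, with a rational point $x$. Its $\CH_0$ group is called universally trivial when $\deg:\CH_0(X_L)\to\Z$ is bijective for all extensions $L/k$. This can be tested on the generic point $\delta_X\in X(k(X))$: by \cite{ACP}, it holds if and only if the class of $\delta_X$ comes from $\CH_0(X)$. It is also equivalent to a Chow-theoretic decomposition of the diagonal
\begin{equation}\label{dec}
\Delta_X=X\times x+Z\quad\text{in }\CH_{\dim X}(X\times X),
\end{equation}
where the support of $Z$ does not dominate the first factor. Stably rational varieties have this property.

For a smooth complex cubic threefold, Voisin \cite{Voi} showed that \eqref{dec} exists exactly when the minimal class $\theta^4/4!$ of the intermediate Jacobian is algebraic. This happens for special cubics \cite{Voi,CT,YYZ}, some of which are even stably rational \cite{TZ}. It fails for the very general one, by Engel, de Gaay Fortman and Schreieder \cite{EFS}. Mboro extended Voisin's criterion to algebraically closed fields of odd characteristic. With a theorem of Schoen \cite{Sch}, he deduced that all smooth cubic threefolds over $\overline{\mathbb F}_p$, $p>2$, satisfy \eqref{dec} if the Tate conjecture holds for divisors on surfaces over finite fields \cite[Theorem 1.3]{Mbo}. We remove this hypothesis, and we obtain the decomposition over the field of definition.

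\begin{theorem}\label{main}
Let $k$ be a finite field of odd characteristic and $X\subset\PP^4_k$ a smooth cubic hypersurface.
\begin{enumerate}
\item[(i)] There are an extension $k'/k$ of odd degree, a smooth projective curve $D$ over $k'$, and a dominant rational map $D\times\PP^2\dashrightarrow X_{k'}$ of odd degree.
\item[(ii)] $X$ admits a Chow-theoretic decomposition of the diagonal over $k$. Thus $\CH_0(X_L)=\Z$ for every field $L\supset k$.
\end{enumerate}
\end{theorem}

The curve $D$ comes from the following result.

\begin{theorem}\label{tate}
Let $A$ be an abelian variety of dimension $n$ over a finite field $k$ of odd characteristic. Then the cycle map $\CH_1(A)\otimes\Z_2\to H^{2n-2}(A,\Z_2(n-1))$ is surjective.
\end{theorem}

The target is the cohomology of $A$ over $k$. It surjects onto the Galois invariants of $H^{2n-2}(A_{\bar k},\Z_2(n-1))$. The algebraicity of these invariants was known for direct summands of products of Jacobians, see Beckmann--de Gaay Fortman \cite{BF} and Scavia--Suzuki \cite{SS1}. The strong form is proved in \cite{SS2} for the cube of the Fermat cubic curve, with some restrictions on the primes, and in \cite{TX} for separably rationally connected fibrations over a curve.

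\begin{remark}
(1) Theorem \ref{main}(ii) implies the same statement over every algebraic extension of $\mathbb F_p$, $p>2$. Passing from $\bar k$ to $k$ is not formal. Indeed, a smooth cubic surface is rational over $\bar k$, but it may have a nonzero Brauer group over $k$.

(2) We prove nothing in characteristic $2$, since we use that multiplication by $2$ is \'etale. We make no claim on stable rationality or on cubics of higher dimension.
\end{remark}

To prove Theorem \ref{tate} we divide curve classes by $2$. If a map from a curve $C$ to $A$ factors through an involution $\iota$, then $C/\iota$ has half the class of $C$. When the class of $C$ is only known to be even, such an involution still exists topologically, after collapsing some handles. We move $C$ until Frobenius commutes with a small perturbation of $\iota$. Its graph then gives a Tate class on an \'etale cover of $\Sym^2C$, a surface for which the Tate conjecture is known. The idea of creating Tate classes with Chebotarev's theorem is Schoen's \cite{Sch}. The obstruction to matching Frobenius with $\iota$ is measured by Johnson's homomorphism, whose relation with arithmetic cycle classes is studied in \cite{HM}.

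Section 2 deduces Theorem \ref{main} from Theorem \ref{tate}. Section 3 proves Theorem \ref{tate} under a condition $(*)$, which asserts that certain families of curves have large integral monodromy. Section 4 establishes $(*)$.

From now on $k=\mathbb F_q$ with $q$ odd. An \emph{odd extension} is a finite extension of odd degree. By the Lang--Weil estimates, a general point of a geometrically irreducible variety can be chosen over an odd extension. We fix $\Z_2(1)\simeq\Z_2$ over $\bar k$. We use the following classical facts on a smooth cubic threefold $X$.
\begin{enumerate}
\item The surface of lines is geometrically irreducible, and the universal line has degree $6$ over $X$. A general line $l$ gives a map $\PP^1\times\PP^2\dashrightarrow X$ of degree $2$ \cite{AK1,Mur}.
\item The blow-up $\widetilde X$ of $l$ is a conic bundle over $\PP^2$ whose discriminant is a smooth quintic $B$. The components of the singular fibres form a connected \'etale double cover $\widetilde B\to B$, with involution $\sigma$. Its Prym variety $J(X)$ has dimension $5$, and the polarization of the Jacobian of $\widetilde B$ restricts to $2\theta$ with $\theta$ principal \cite{Mur,Bea}.
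\item Over $\bar k$, the cylinder map $\psi:H^1(\widetilde B,\Z_2)\to H^3(\widetilde X,\Z_2)=H^3(X,\Z_2)$ satisfies $\psi(x)\cdot\psi(y)=\pm(x-\sigma x)\cdot y$ \cite[Chapitre II]{Bea}.
\item The line bundles on $\widetilde B$ with norm $\omega_B=\mathcal O_B(2)$ and odd $h^0$ form a torsor $P^-$ under $J(X)$. Twisting by $x-\sigma x$ changes the parity of $h^0$ \cite{Mum}. By Lang's theorem $P^-\simeq J(X)$.
\end{enumerate}

\section{Secant lines and decomposition of the diagonal}
\subsection{The degree of the secant map}
As in \cite{Voi}, we use the residual point map on the Hilbert square $X^{[2]}$. The next computation is an analogue, for families of curves, of the one giving parametrizations of odd degree of special cubic fourfolds \cite{Has}.

\begin{proposition}\label{secant}
Let $D$ be a smooth projective geometrically connected curve over $k$ and $K=k(D)$. Let $\Gamma$ be a smooth conic over $K$ and $s:\Gamma\to X_K$ a morphism, birational onto its image. Let $Z\subset D\times X$ be the closure of the image and $z\in H^1(D_{\bar k},\Z_2)\otimes H^3(X_{\bar k},\Z_2)$ the K\"unneth component of its class. If $z^2\equiv2\pmod4$, there is a dominant map $D\times\PP^2\dashrightarrow X$ of odd degree.
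\end{proposition}
\begin{proof}
We have $\Sym^2\Gamma\simeq\PP^2_K$. So $s$ gives a morphism $w:W\to X^{[2]}$, where $W$ is a normal projective variety birational to $D\times\PP^2$. The secant lines form a $\PP^1$-bundle over $W$, with a map $\phi$ to $\PP^4$. The degree of $\phi$ is $N=\deg w^*(c_1^3-2c_1c_2)$, where $c_1,c_2$ are the Chern classes of the rank two bundle $\mathcal O_X(1)^{[2]}$.

Let $\rho:\widetilde{X\times X}\to X\times X$ be the blow-up of the diagonal, $e$ the class of the exceptional divisor, and $r$ the quotient map to $X^{[2]}$. Let $h_1,h_2$ be the hyperplane classes, so that $h_1e=h_2e$, and put $\eta=\sum_{i=0}^3h_1^ih_2^{3-i}$. The Chern roots of $r^*\mathcal O_X(1)^{[2]}$ are $h_1$ and $h_2-e$. Hence
$$r^*(c_1^3-2c_1c_2)=\eta+e(-6h_1^2+4h_1e-e^2).$$
Write $[\Delta_X]=\eta/3+\delta_{3,3}$ with $\delta_{3,3}\in H^3\otimes H^3$. Since $c(T_X)=1+2h+4h^2+\cdots$, the key formula for a blow-up gives
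$$\eta/3+\rho^*\delta_{3,3}=e(4h_1^2-2h_1e+e^2).$$
Adding the two equalities, we get
$$r^*(c_1^3-2c_1c_2)+\rho^*\delta_{3,3}=2\,(\eta/3-e\,r^*c_2).$$
Both $\eta=r^*r_*(h_1^3+h_1^2h_2)$ and $e=-r^*c_1(\mathcal O_X^{[2]})$ come from $X^{[2]}$. So the value of the right side on $r^*w_*[W]$ lies in $4\Z_2$. The cycle $\rho_*r^*w_*[W]$ is the image of $Z\times_DZ$, so the value of the left side is $2N\pm z^2$. Therefore $N$ is odd.

We have $\phi_*\phi^*[X]=N[X]$. The divisor $\phi^*X$ consists of the universal pair, the rational section of residual points, and vertical components. The universal pair maps into the image of $Z$ and contributes $0$. A vertical component is a family of lines contained in $X$, so it contributes a multiple of $6$. The residual point map $W\dashrightarrow X$ thus has odd degree.
\end{proof}

\subsection{Families of rational curves}
We now lift a curve of the Prym variety to a family of rational curves on $X$. The obstruction lies in the Brauer group of a global field, and we remove it by reciprocity.

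\begin{lemma}\label{open}
There is an open subset $P^0\subset P^-$, with complement of codimension at least $2$, such that:
\begin{enumerate}
\item[(i)] each point of $P^0$ is the class of a unique effective divisor $a$, and the conic $\Gamma_a$ which cuts out the norm of $a$ has no singular point on $B$;
\item[(ii)] the general $\Gamma_a$ is smooth and transverse to $B$;
\item[(iii)] the locus where $\Gamma_a$ is singular is a union of at most two geometrically irreducible divisors defined over $k$.
\end{enumerate}
\end{lemma}
\begin{proof}
The effective divisors whose norm is cut out by a conic form a finite cover of $\PP^5$. Hence the locus $h^0\geq3$ in $P^-$ has dimension at most $3$. On its complement, $a\mapsto\Gamma_a$ is quasi-finite, hence dominant. Conics with a singular point on $B$ have codimension $2$. This gives (i) and (ii).

A general line of $\PP^2$ cuts out on $B$ a divisor with $32$ lifts to $\widetilde B$. The $16$ lines disjoint from $l$ in the corresponding cubic surface give $16$ of these lifts, and their images under $\sigma$ give the others. So the lifts form two geometrically irreducible families defined over $k$: the image $S$ of the surface of lines, and $\sigma S$. Each component of the locus in (iii) dominates the variety of pairs of lines. It is therefore dense in one of $S+S$, $\sigma S+\sigma S$ and $S+\sigma S$. Since $5$ is odd, the parity of $h^0$ on the third differs from its parity on the first two.
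\end{proof}

\begin{lemma}\label{curve}
Suppose $J(X)$ contains a curve of odd degree with respect to $\theta$. After an odd extension with $q>11$, there are a smooth projective geometrically connected curve $D$ and a morphism $a:D\to P^0$ such that $\deg a^*\theta$ is odd, the generic conic is smooth and transverse to $B$, and the conic is singular over at most two closed points of $D$.
\end{lemma}
\begin{proof}
Translate the curve to a general position in $P^-$, and embed its normalization $D_0$ in $P^-\times\PP^m$. Let $Y$ be a general complete intersection surface of high degree containing $D_0$. It is smooth \cite{AK2}. By Bertini's theorem, $P^-\setminus P^0$ has finite preimage in $Y$, and the closures of the divisors in Lemma \ref{open}(iii) have as preimages distinct geometrically irreducible curves $B_i$.

Consider $|D_0+2H|$ with $H$ sufficiently ample on $Y$. Its members have odd degree. Its geometric monodromy is $2$-transitive on each set $D\cap B_i$. A member simply tangent to $B_i$ at one point, and otherwise transverse to these curves, gives a transposition of $D\cap B_i$ which is trivial on the other set. The monodromy group is thus the full product of the symmetric groups. By Chebotarev's theorem, every dense open subset of the linear system has a closed point of odd degree whose Frobenius is transitive on each $D\cap B_i$. This point gives $D$.
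\end{proof}

\begin{proposition}\label{lift}
Let $D$ be as in Lemma \ref{curve} and let $\Gamma$ be the generic conic. There is a morphism $s:\Gamma\to X_K$, birational onto its image, for which $z^2=\pm2\deg a^*\theta$.
\end{proposition}
\begin{proof}
The restriction $X_\Gamma$ of $\widetilde X_K$ to $\Gamma$ is a smooth surface with ten geometric singular fibres. The divisor $a$ selects one component in each; call their sum $E_a$. Contracting $E_a$ gives a smooth conic bundle $X'\to\Gamma$. We claim that it has a section.

Over a separable closure of $K$, $X'$ is a Hirzebruch surface. If it has a negative section, that section descends to $K$. Otherwise $X'=\Gamma\times\Gamma'$ for a conic $\Gamma'$. Let $v$ be a place with $\Gamma(K_v)\neq\emptyset$. Then some $K_v$-point of $\Gamma$ reduces to a point outside $B$. Indeed, a reduction lying on $B$ is a smooth rational point of the special fibre. Its component then has more than $12$ rational points, one of which is smooth and outside $B$, and Hensel's lemma applies. The fibre of $\widetilde X$ over such a $K_v$-point has good reduction, so it has a point. Thus $\Gamma'(K_v)\neq\emptyset$.

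The set of places where $\Gamma'$ has no point is therefore contained in the corresponding set for $\Gamma$, which has at most two elements. Both sets have even cardinality. So the first is empty or equal to the second. By the Brauer--Hasse--Noether theorem, $\Gamma'\simeq\PP^1$ or $\Gamma'\simeq\Gamma$, and the claim follows.

Now $X'$ is the projectivization of a vector bundle. So it has a section $s$ which avoids the ten contracted points and is not contained in the exceptional divisor of $\widetilde X$. This section maps birationally onto its image in $X_K$. The class $2s+K_{X'/\Gamma}$ comes from $\Gamma$, and $K_{X_\Gamma/\Gamma}=K_{X'/\Gamma}+E_a$. Hence, with rational coefficients, $2s-E_a$ is the restriction of a divisor class of $\widetilde X$. Its closure in $D\times\widetilde X$ is then a sum of a constant cycle and vertical cycles. These have no K\"unneth component of type $(1,3)$, so $2z=(1\otimes\psi)u$, where $u\in H^1(D_{\bar k})\otimes H^1(\widetilde B_{\bar k})$ is the component of $a$. We have $\sigma u=-u$ and $u^2=-2\deg a^*(2\theta)$. Therefore $4z^2=\pm2u^2=\pm8\deg a^*\theta$.
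\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, assuming Theorem \ref{tate}]
Choose a general line over an odd extension. The class $\theta^4/4!$ is integral and Galois invariant, so it is a $\Z_2$-linear combination of classes of curves. Its degree is $5$, so one of these curves has odd degree. Lemma \ref{curve} and Propositions \ref{lift} and \ref{secant} give (i).

Consider any map $D\times\PP^2\dashrightarrow X_{k'}$ of degree $N$ over an extension $k'$ of degree $d$. Its generic fibre is a $0$-cycle on $(D\times\PP^2)_{k'(X)}$ which the graph sends to $N\delta_{X_{k'}}$. This $0$-cycle comes from $\CH_0(D\times\PP^2)$, because $\Pic(D\times X_{k'})=\Pic(D)\oplus\Pic(X_{k'})$. Taking norms, we see that $dN\delta_X$ comes from $\CH_0(X)$. By (i) this holds for an odd value of $dN$. It also holds for $N=2$ and all large $d$, since general lines exist over all large extensions. So $\delta_X$ comes from $\CH_0(X)$. Finally $X(k)\neq\emptyset$ by Chevalley--Warning, and (ii) follows.
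\end{proof}

\section{One-cycles on abelian varieties}
We prove Theorem \ref{tate}, and may assume $n\geq2$. Let $T=T_2A$ and let $F$ be the arithmetic Frobenius. Fundamental groups of topological surfaces and of projective curves over $\bar k$ are replaced by their pro-$2$ completions. Homology is continuous, with coefficients in $\Z_2$.

\subsection{Cycle classes and group homology}\label{formal}
A \emph{group over $T$} is a finitely generated pro-$2$ group $Q$ with a homomorphism $f:Q\to T$. An \emph{automorphism of degree} $d\in\widehat\Z$ is an automorphism $\gamma$ of $Q$ with $f\gamma=F^df$. On the completed bar complex of $Q$, and on $H_2$ and $H_3$, we let it act by $q^{-d}\gamma_*$. This convention applies also to $F$ acting on $Q=T$.

Let $\HH(Q,\gamma)$ be the third homology group of the cone of $\gamma-1$. Its elements are represented by pairs $(b,y)$, where $b$ is a $2$-cycle and $\partial y=\gamma b-b$. For a positive integer $d$ it equals $H_3(Q\rtimes_\gamma\widehat\Z,\Z_2(-1))$. By Poincar\'e duality over $k$, the group $\HH:=\HH(T,F)$ is $H^{2n-2}(A,\Z_2(n-1))$. There is an exact sequence
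\begin{equation}\label{hs}
0\to(\wedge^3T)/(F-1)\to\HH\to(\wedge^2T)^F\to0.
\end{equation}
Push-forward followed by corestriction is the map
\begin{equation}\label{push}
\HH(Q,\gamma)\to\HH,\qquad(b,y)\mapsto\bigl((1+F+\dots+F^{d-1})f_*b,\ f_*y\bigr).
\end{equation}

Suppose that $H_3(Q)\to H_3(T)$ is zero, and let $\beta\in H_2(Q)$. If $\gamma$ has degree $1$ and fixes $\beta$, all lifts of $\beta$ to $\HH(Q,\gamma)$ have the same image $\cl_\beta(\gamma)\in\HH$. If $h$ has degree $0$ and fixes $\beta$, and $(b,y)$ is a lift, then $f_*y$ is a cycle. Its class $\tau_\beta(h)\in H_3(T)=\wedge^3T$ is independent of the choices. These constructions are functorial in $Q$ and additive in $\beta$. The map $\tau_\beta$ is a continuous homomorphism, and
\begin{equation}\label{rules}
\cl_\beta(h\gamma)=\cl_\beta(\gamma)+\tau_\beta(h),\qquad\tau_\beta(\gamma h\gamma^{-1})=F\tau_\beta(h).
\end{equation}
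For the first formula, write $h\gamma b-b=h(\gamma b-b)+(hb-b)$. For the second, use the representative $\gamma b$. We omit $\beta$ when it is the fundamental class of a surface group. If $(C,o)\to(A,0)$ is a pointed curve of positive genus over $k$, with Frobenius $F_C$, then $\cl(F_C)$ is its cycle class.

\subsection{Surface groups}
Let $\Sigma_g$ be a closed oriented pointed surface of genus $g\geq3$ and $\pi_g$ its fundamental group. All curves and subsurfaces avoid the base point. Let $M_g\subset\mathrm{Aut}(\pi_g)$ be the closure of the image of the mapping class group. It surjects onto $\Sp(H_1(\pi_g))$; let $I_g$ be the kernel. We need three facts.

(a) \emph{Johnson's homomorphism $\tau_J:I_g\to\wedge^3H_1(\pi_g)$ is surjective, and its kernel is topologically generated by Dehn twists about separating curves. If two curves of class $c$ bound a subsurface of genus one with symplectic basis $x,y$, the quotient of their twists has image $\pm c\wedge x\wedge y$.}

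Here $\tau_J$ is defined by mapping tori, so that $\tau=\wedge^3f\circ\tau_J$ on $I_g$. For the discrete Torelli group these are theorems of Johnson \cite{J1,J2}, and they pass to its closure. That closure is $I_g$. Indeed, the quotient of $I_g$ by it is a pro-$2$ group. By the congruence subgroup property \cite{BMS} it is also a quotient of $\prod_{\ell\neq2}\Sp_{2g}(\Z_\ell)$, so it is trivial.

(b) Let $\mathcal M$ be the stack of smooth pointed curves of genus $g$ over the Witt ring $W(k)$, with a complex base point. Its fundamental group acts on $\pi_g$. Since $\mathcal M$ is smooth, the kernel of $\deg:\pi_1(\mathcal M)\to\widehat\Z$ is a quotient of $\pi_1(\mathcal M_{\mathbb C})$, so its image is $M_g$. The elements of degree $1$ give a coset $\Phi_g$ of $M_g$, which surjects onto the symplectic similitudes of multiplier $q$. For a pointed curve $C$ over $k$, geometric paths in $\mathcal M$ give isomorphisms $\pi_g\simeq\pi_1(C_{\bar k})$. We call them \emph{markings}; they form an $M_g$-torsor. \emph{Under a marking, $F_C$ lies in $\Phi_g$, and the geometric monodromy of any family containing $C$ lies in $M_g$.}

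(c) \emph{If an element of $\Phi_g$ preserves a subgroup of index two, its restriction lies in $\Phi_{2g-1}$. If $p:\pi_g\to\pi_{g'}$ collapses $g-g'$ handles, every element of $\Phi_{g'}$ lifts to $\Phi_g$.}

For the first assertion, the stack of pointed \'etale double covers is finite \'etale over $\mathcal M$ and maps to the stack of genus $2g-1$. For the second, smooth a stable curve over $W(k)[1/p]$ with two components, of genera $g'$ and $g-g'$, meeting at a rational point. Specialization to the first component is the map $p$ and is Galois equivariant. So one element of $\Phi_{g'}$ lifts. Every mapping class lifts, as it can be made trivial on a disc. By compactness all of $M_{g'}$ lifts.

\medskip
Let $\pi$ be a surface group with a surjection $f:\pi\to T$. Put
$$N_j=f^{-1}(2^jT),\qquad V_j=\ker(H_1(N_j)\to T),\qquad V_\infty=H_1(\ker f)=\varprojlim V_j.$$
The maps $V_\infty\to V_j$ are surjective. The group $V_\infty$ is a module over the local ring $R=\Z_2[[T]]$, which has the involution $\bar t=t^{-1}$. The forms $\sum_{t\in T/2^j}(x\cdot ty)\,t$ on the $H_1(N_j)$ define a skew-Hermitian form $\langle\ ,\ \rangle$ on $V_\infty$, linear in the first variable. A value $\langle x,y\rangle$ is a unit exactly when the images of $x$ and $y$ in $V_0$ have odd intersection number.

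For isotropic $u\in V_\infty$ put $\mathsf T_u(x)=x+\langle x,u\rangle u$. Call $u$ \emph{admissible} if moreover $\langle V_\infty,u\rangle=R$. In that case let $\mathcal U_u$ be the group of isometries which fix $u$ and act trivially on $u^\perp/Ru$. The groups $\mathcal U_u$ generate a closed normal subgroup $\mathcal E$ of the isometry group. In Section 4 we prove:

\medskip
$(*)$ \emph{Let $c\in\HH$ be algebraic. After an odd extension, there is a family of smooth pointed curves of genus $g>4n+1$, with a pointed map to $A$, over an open subset $U$ of a projective space, with the following properties. The fibre $C$ over some $k$-point has class $c+2c'$ with $c'$ algebraic. The map $\pi=\pi_1(C_{\bar k})\to T$ is surjective. The image of $\pi_1(U_{\bar k})$ in $\mathrm{Aut}(V_\infty)$ contains $\mathcal E$.}
\medskip

In such a family $\tau$ vanishes on $\pi_1(U_{\bar k})$. Indeed, it is Frobenius equivariant by \eqref{rules}. The eigenvalues have absolute value $q$ on $H_1(U_{\bar k},\Q_2)$, and $q^{1/2}$ for the twisted action on $\wedge^3T$.

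\begin{lemma}\label{witt}
Let $x_1,\dots,x_m$ and $x'_1,\dots,x'_m$ be two families in a unimodular symplectic $\Z_2$-lattice, each linearly independent modulo $2$, with the same Gram matrix. Suppose $x_i=x_i'$ for $i\leq r$. Then the first family is sent to the second by a product of transvections along primitive vectors orthogonal to $x_1,\dots,x_r$.
\end{lemma}
\begin{proof}
By induction it suffices to send $x=x_{r+1}$ to $x'=x'_{r+1}$. If $x\cdot x'$ is odd, use a transvection along $x'-x$. Otherwise choose $v$ orthogonal to $x_1,\dots,x_r$ with $x\cdot v$ and $x'\cdot v$ odd, and first replace $x$ by $x+(x\cdot v)v$.
\end{proof}

\begin{proposition}\label{johnson}
Let $f:\pi_g\to T$ be surjective, with $g>4n$. Fix a handle of $\Sigma_g$ with trivial image in $T$, and let $W_0\subset V_\infty$ be the unimodular plane spanned by its lifts. For $t\in T$, let $m_t$ be multiplication by $t$ on $W_0$ and the identity on $W_0^\perp$. Then every $h\in M_g$ of degree $0$ with $\tau(h)=0$ acts on $V_\infty$ as $m_t\epsilon$, with $t\in T$ and $\epsilon\in\mathcal E$.
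\end{proposition}
\begin{proof}
The elements of $\ker\tau$ which act in this way form a closed subgroup $\mathcal N$.

\emph{Step 1. $\mathcal N$ contains every $M_g$-conjugate of a Dehn twist whose curve has trivial image in $T$.} Changing the marking, we may assume that it is the twist about a curve $c$. It acts trivially on the quotient of $\pi_g$ by $c$, and this quotient has $H_3=0$. So $\tau$ vanishes on it. It acts on $V_\infty$ as $\mathsf T_{\tilde c}^{\pm1}$, where $\tilde c$ is a lift of $c$. If $\tilde c$ is admissible we are done.

The complement of $c$ contains a subsurface with one boundary component and genus greater than $2n$. Its homology meets $V_0$ in a direct summand of corank at most $2n$, which thus contains a hyperbolic pair. Change the marking by a limit of mapping classes of the subsurface, so that this pair is represented by a handle. We obtain an admissible $u$ orthogonal to $\tilde c$. If $\tilde c$ is not admissible, then $u+\tilde c$ is. Since $\mathsf T_{u+\tilde c}\mathsf T_{\tilde c}^{-1}\in\mathcal U_u$, we get $\mathsf T_{\tilde c}\in\mathcal E$.

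\emph{Step 2. $\tau_J(\mathcal N\cap I_g)=V_0\wedge\wedge^2H_1(\pi_g)$.} By Step 1 and (a), the left side contains $c\wedge x\wedge y$ for $c\in V_0$ primitive and $x,y\in c^\perp$ with $x\cdot y=1$. These elements span $c\wedge\wedge^2c^\perp$. Let $a,b$ be a symplectic basis of the fixed handle and $H'$ its orthogonal complement. Sliding the handle along a simple loop $y$ of the complement acts as $m_{f(y)}^{\pm1}$ and has image $\pm a\wedge b\wedge y$. So the left side contains
$$a\wedge\wedge^2H'+b\wedge\wedge^2H'+a\wedge b\wedge H'.$$
Let $v\in V_0\cap H'$ and $x,y\in H'$. Add multiples of $b$ to $x$ and $y$ to get $x',y'\in(a+v)^\perp$. Then $(a+v)\wedge x'\wedge y'$ is congruent to $v\wedge x\wedge y$ modulo the displayed module. This proves Step 2.

Now let $h$ be as in the statement. It fixes $V_0^\perp\subset H_1(\pi_g)$ pointwise. By Lemma \ref{witt} and Step 1 we may assume $h\in I_g$. By Step 2 we may assume $\tau_J(h)=0$. Then $h\in\mathcal N$ by (a) and Step 1.
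\end{proof}

\subsection{An involution compatible with Frobenius}
For a surface group $\pi$ over $T$, put
$$Q_\infty(\pi)=(\pi\times_T\pi)\rtimes\mathfrak S_2\ \subset\ Q(\pi)=(\pi\times_{T/2}\pi)\rtimes\mathfrak S_2.$$
These are groups over $T$ through $(x,y)\mapsto(f(x)+f(y))/2$. The map $H_3(Q_\infty(\pi))\to H_3(T)$ is zero. Indeed, on the subgroup $\pi\times_T\pi$ of index two it factors through $H_3(\pi)=0$, and $H_3(T)$ has no torsion.

Put $H=H_1(N_1)\otimes\Q_2$ and $V=V_1\otimes\Q_2$. By transfer, $H_2(Q(\pi))\otimes\Q_2$ is the space of invariants of $T/2\times\mathfrak S_2$ in $H_2(N_1\times N_1)\otimes\Q_2$. Hence
\begin{equation}\label{end}
H_2(Q(\pi))\otimes\Q_2=\Q_2\oplus\{\text{self-adjoint $T/2$-equivariant endomorphisms of }H\}.
\end{equation}
Monodromy acts trivially on the first summand and by conjugation on the second.

\begin{proposition}\label{model}
Consider a family as in $(*)$ whose fibre $C$ has class $2\alpha$, with $\alpha\in\HH$. There are $\gamma\in\pi_1(U)$ of degree $1$ and an element of $\HH(Q(\pi),\gamma)$ with image $\alpha$, whose endomorphism of $H$ is diagonalizable with eigenvalues $1,-1,0$. The eigenspaces $H^-$ and $H^0$ of the last two eigenvalues lie in $V$.
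\end{proposition}
\begin{proof}
\emph{Step 1. A model.} Let $\bar\alpha\in\wedge^2T$ be the image of $\alpha$, and $(t_i)$ a basis of $T$. On $T\oplus T^\vee\oplus\Z_2a\oplus\Z_2b$, the bivector $\bar\alpha+\sum t_i\wedge t_i^\vee+a\wedge b$ is unimodular. The automorphism $F\oplus q\,{}^t\!F^{-1}\oplus1\oplus q$ multiplies it by $q$. Identify this lattice with the homology of $\pi'=\pi_{2n+1}$, and lift the automorphism to $\gamma'\in\Phi_{2n+1}$. The first projection makes $\pi'$ a group over $T$. By (a), \eqref{hs} and \eqref{rules}, we may modify $\gamma'$ by $I_{2n+1}$ so that $\cl(\gamma')=\alpha$.

Let $\pi''\subset\pi'$ be the subgroup where the coefficient of $a$ is even. It has genus $4n+1$ and surjects onto $T$. By (c), the restriction $\gamma''$ of $\gamma'$ lifts along $p:\pi_g\to\pi''$ to some $\gamma_0\in\Phi_g$. Then $\cl(\gamma_0)=\cl(\gamma'')=2\alpha$.

\emph{Step 2. The graph of the involution.} Choose $s\in\pi'\setminus\pi''$ with $f(s)=0$, and let $\varsigma$ generate $\mathfrak S_2$. The formulas $x\mapsto(x,sxs^{-1})$ on $\pi''\rtimes\widehat\Z$ and $s\mapsto(1,s^2)\varsigma$ define a homomorphism
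$$\pi'\rtimes\widehat\Z\to Q_\infty(\pi'')\rtimes\widehat\Z$$
over $T\rtimes\widehat\Z$. So the image $\beta''$ of the fundamental class of $\pi'$ is fixed by $\gamma''$, and $\cl_{\beta''}(\gamma'')=\alpha$. Its transfer to $\pi''\times_T\pi''$ is the graph of conjugation by $s$. Its endomorphism in \eqref{end} is the involution $\iota$ induced by this conjugation.

We move $\beta''$ to $\pi_g$. Let $\mathcal K$ and $\mathcal K''$ be the complexes of chains of $\pi_g$ and $\pi''$ with coefficients in $R$. The complex $\mathcal K$ is equivalent to the cellular complex $R\to R^{2g}\to R$, with homology $\Z_2$ in degree $0$ and $V_\infty$ in degree $1$, and no other homology. The collapsed handles split off:
$$\mathcal K\simeq\mathcal K''\oplus W[1],\qquad V_\infty=V''_\infty\perp W,$$
where $W=\ker p_*$ is free and unimodular. Let $i:\mathcal K''\to\mathcal K$ be the inclusion.

Maps $\mathcal K''\to\mathcal K$ are determined up to homotopy by their effect on homology, because $\mathrm{Ext}^1_R(\Z_2,V_\infty)=0$. To see this vanishing, note that $V_\infty$ is the kernel of $R^{2g}/R\to R$. So the group embeds in $\mathrm{Ext}^1_R(\Z_2,R^{2g}/R)$, which is zero since $\mathrm{Ext}^j_R(\Z_2,R)=0$ for $j<2n$.

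The homology of $Q_\infty(\pi_g)$ is the hyperhomology of $T\times\mathfrak S_2$ with coefficients in $\mathcal K\widehat\otimes\mathcal K$. This construction takes homotopic maps of complexes to equal maps, by Steenrod's lemma \cite[Lemma 1.1]{May}. Put $\beta=i_*\beta''\in H_2(Q_\infty(\pi_g))$. The automorphism $\gamma_0$ preserves $W$, hence $W^\perp$, so $\gamma_0i$ is homotopic to $i\gamma''$. Thus $\gamma_0$ fixes $\beta$. As $p_*\beta=\beta''$, we have $\cl_\beta(\gamma_0)=\alpha$. The endomorphism of $H$ attached to $\beta$ is $\iota\oplus0$. It has the stated properties, since $f\iota=f$ and $f$ vanishes on the collapsed handles.

\emph{Step 3. Comparison with $C$.} The fundamental classes of $\pi_g$ and $\pi$ have the same image $2\bar\alpha$. Apply Lemma \ref{witt} to the two dual embeddings of $T^\vee$. It gives a marking $\pi_g\simeq\pi$ over $T$. Then $h=\gamma_0F_C^{-1}$ lies in $M_g$ and has degree $0$. Since $\cl(\gamma_0)=\cl(F_C)$, we have $\tau(h)\in(F-1)\wedge^3T$. Changing the marking by $\phi\in I_g$ changes $\tau(h)$ by $\pm(F-1)\tau(\phi)$. So we may assume $\tau(h)=0$.

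Apply Proposition \ref{johnson} with one of the collapsed handles: $h$ acts on $V_\infty$ as $m_t\epsilon$. By $(*)$, some $\nu\in\pi_1(U_{\bar k})$ acts as $\epsilon$. Put $\gamma=\nu F_C$ and $h'=\gamma\gamma_0^{-1}=\nu h^{-1}$. Then $\tau(h')=0$, and $h'$ acts as $m_t^{-1}$, hence trivially on $V''_\infty$. So $h'i$ is homotopic to $i$, and $h'$ fixes $\beta$.

The transfer of $\beta$ to $\pi\times_T\pi$ maps to $2\beta$ in $H_2(Q_\infty(\pi))$. It maps to the fundamental class under the first projection, as one checks after applying $p$. Therefore $2\tau_\beta(h')=\tau(h')=0$, and $\tau_\beta(h')=0$. By \eqref{rules}, $\cl_\beta(\gamma)=\cl_\beta(\gamma_0)=\alpha$. It remains to push forward from $Q_\infty(\pi)$ to $Q(\pi)$.
\end{proof}

\subsection{Dividing a curve class by two}
We keep the notation of Proposition \ref{model}, and write $\beta\in H_2(Q(\pi))$ for the class found there.

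\begin{lemma}\label{cheb}
There are pairs $(\gamma_u,\beta_u)$ arbitrarily close to $(\gamma,\beta)$, where $\gamma_u$ is a Frobenius element of a closed point $u\in U$ and $\beta_u\in H_2(Q(\pi))$ is fixed by $\gamma_u$.
\end{lemma}
\begin{proof}
The space $V$ is the rational Tate module of an abelian subvariety of a Jacobian, so $H=V\perp V^\perp$. Geometric monodromy is trivial on $V^\perp$. It acts on $V$ through $\prod_\chi\Sp(V_\chi)$, where $\chi$ runs through the characters of $T/2$.

Its image in this product is open. Indeed, for admissible $w$ and $r\in R$, the map $x\mapsto x+(r+\bar r)\langle x,w\rangle w$ lies in $\mathcal U_w$. So the Lie algebra of the image contains each $w_\chi^2\in\Sym^2V_\chi=\mathfrak{sp}(V_\chi)$. These elements span, because the $w_\chi$ are Zariski dense in $V_\chi$. For this, take a hyperbolic basis $w_1,w_2$ of $W_0$ and any $v\in W_0^\perp$. Every skew element of $R$ has the form $r-\bar r$, so $w_1+v+rw_2$ is admissible for some $r$. One may then add any element of $\Z_2$ to $r$ and multiply the vector by a unit.

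Choose $e>0$ with $F^e=1$ on $T/2$. The element $\gamma$ preserves $H=H^+\perp H^-\perp H^0$. By openness, we may multiply it by small elements of $\pi_1(U_{\bar k})$ which act trivially on $H^+$ and fill a neighbourhood of $1$ in $\prod_\chi\Sp(H^-_\chi)\times\Sp(H^0_\chi)$. For a general such product $\gamma_1$, the spectra of $\gamma_1^e$ on $H^+,H^-,H^0$ are pairwise disjoint. This Zariski open condition is nonempty: on each cycle of isotypic components, the return map can be made any similitude with the given multiplier.

By Chebotarev's theorem there are Frobenius elements $\gamma_u$ arbitrarily close to $\gamma_1$. By Hensel's lemma the characteristic polynomial of $\gamma_u^e$ then has a corresponding factorization. It gives a decomposition of $H$ into three subspaces close to $H^+,H^-,H^0$. They are stable under $\gamma_u$ and $T/2$, which commute with $\gamma_u^e$. They are orthogonal, since no two eigenvalues from different subspaces have product equal to the multiplier.

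Let $1,-1,0$ act on these subspaces. By \eqref{end} we get a rational class close to $\beta$ and fixed by $\gamma_u$. As $H_2(Q(\pi))$ is finitely generated, it lifts to an integral class $\beta_u$ close to $\beta$. The difference $\gamma_u\beta_u-\beta_u$ is torsion and close to $0$, so it is $0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tate}, assuming $(*)$]
The left term of \eqref{hs} is finite by weights. The right term is rationally spanned by algebraic classes, by Tate's theorem for divisors \cite{T1} and hard Lefschetz. So the algebraic classes form a submodule of finite index in $\HH$. It suffices to show that $\alpha$ is algebraic whenever $2\alpha$ is. For this we may make an odd extension, by a norm argument, and add an algebraic class to $\alpha$. By $(*)$ we are then in the situation of Proposition \ref{model}.

Let $u$ be a closed point of $U$ and $\widetilde C_u$ the pull-back of $C_u$ under multiplication by $2$ on $A$. Let $A[2]$ act diagonally on $\widetilde C_u\times\widetilde C_u$, and put
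$$S=(\widetilde C_u\times\widetilde C_u)/(A[2]\times\mathfrak S_2)=\Sym^2C_u\times_{A,2}A.$$
This is a smooth projective surface over $k(u)$, and addition defines a map $S\to A$. It is dominated by a product of curves. So it satisfies the Tate conjecture, and $\Pic(S)\otimes\Z_2\to H^2(S,\Z_2(1))$ is surjective \cite{T1}, \cite[\S\S4--5]{T2}.

The corresponding quotient stack has geometric pro-$2$ fundamental group $Q(\pi)$. Its $2$-primary cohomology is that of $Q(\pi)\rtimes_{\gamma_u}\widehat\Z$, by the Hochschild--Serre spectral sequence and the case of curves. An element of $\HH(Q(\pi),\gamma_u)$ thus gives a linear form on $H^3(S,\Q_2/\Z_2(1))$, that is, a class in $H^2(S,\Z_2(1))$. Its image under \eqref{push} is the push-forward of this class to $A$, so it is algebraic.

Let $(b,y)$ represent the element given by Proposition \ref{model}, and take $(\gamma_u,\beta_u)$ as in Lemma \ref{cheb}. Continuous surjections of profinite groups are open. So we can choose a cycle $b_u$ representing $\beta_u$, and $y_u$ with $\partial y_u=\gamma_ub_u-b_u$, such that $(b_u,y_u)$ tends to $(b,y)$. Moreover $\deg u$ tends to $1$ in $\widehat\Z$. By \eqref{push}, $\alpha$ is a limit of algebraic classes. Hence it is algebraic.
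\end{proof}

\section{Monodromy of curves mapping to an abelian variety}
It remains to prove $(*)$. The argument is in the spirit of the theory of vanishing lattices \cite{Jan}, here with coefficients in $R$. For the monodromy of linear systems on simply connected complex surfaces, see \cite{BS}.

\subsection{A linear system and its vanishing cycles}
Modulo twice an algebraic class, $c$ is the class of a smooth projective curve $D_0\to A$, possibly disconnected. Embed $D_0$ in $A\times\PP^m$, and choose a $k$-point $o$ over $0$, outside $D_0$. After an odd extension, there is a smooth complete intersection surface $Y_0$ containing $D_0\cup\{o\}$ \cite{AK2}, with a second $k$-point. Let $Y$ be the blow-up of this second point and $E$ the exceptional curve. By the Lefschetz theorem $\pi_1(Y_{\bar k})=\pi_1(A_{\bar k})$.

Let $L_0=D_0+2H$, with $H$ so ample that sections of $L_0$ have arbitrary $4$-jets at any five points of $Y_0$. Let $\mathbf P$ be the system of members of $|L_0-2E|$ through $o$, and $U\subset\mathbf P$ the locus of smooth curves. We may assume that $U(k)\neq\emptyset$ and that the genus satisfies $g>4n+1$. The members have the required class, and $\pi\to T$ is surjective because they are ample. From now on we work over $\bar k$. Let $G$ be the image of $\pi_1(U)$ in $\mathrm{Aut}(V_\infty)$.

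Put $Y^0=Y\setminus(E\cup\{o\})$. A general pencil in $\mathbf P$ is a Lefschetz pencil with nodes in $Y^0$. For $y\in Y^0$, a general pencil of members singular at $y$ becomes a Lefschetz pencil on the blow-up of $y$. Its singular fibres come from members of $\mathbf P$ with exactly two nodes, both in $Y^0$. In both cases, the assumption on jets shows that all other singular fibres occur in codimension at least $2$.

Let $Y_j\to Y$ be the pull-back of multiplication by $2^j$. Take a nodal member of $\mathbf P$, a path to it from the base point, and a compatible system of lifts of one node to the $Y_j$. They define an isotropic element of $V_\infty$, up to sign. We call it a \emph{vanishing cycle} if the node lies in $Y^0$. Two distinct nodes in $Y^0$ of the same member, with the same path, give an orthogonal pair, called a \emph{vanishing pair}.

\begin{lemma}\label{van}
Up to signs, $G$ is transitive on vanishing cycles and on vanishing pairs. It contains $\mathsf T_\delta$ for each vanishing cycle $\delta$. The vanishing cycles generate $V_\infty$ topologically. For fixed $\delta$, the second members of the vanishing pairs $(\delta,\delta')$ generate $\delta^\perp/R\delta$ topologically.
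\end{lemma}
\begin{proof}
By compactness we may work at a finite level $j$. Consider the nodal members together with one or two points of $Y_j$ lying over distinct nodes in $Y^0$. They form an open subset of a projective bundle over an open subset of $Y_j$ or $Y_j^2$, hence an irreducible variety. Vanishing cycles are locally constant along a family of nodes, and transitivity follows. The Picard--Lefschetz formula \cite[XV]{SGA7} for the first pencil gives $\mathsf T_\delta\in G$.

Pull this pencil back to $Y_j$ and blow up its base points. We get a fibration over $\PP^1$ with a section and nodal fibres. Consider a class in $H^1$ of a smooth fibre, with finite $2$-primary coefficients, which is zero on all vanishing cycles. It is monodromy invariant and extends across the singular fibres. By the Leray spectral sequence it comes from $Y_j$. Dually, the vanishing cycles span the kernel of $H_1(N_j)\to H_1(Y_j)=2^jT$, which is $V_j$.

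Finally, let $\delta$ come from a general member with a node at $y$. Specialization identifies $\delta^\perp/R\delta$ with the module $V_\infty$ of its normalization. The previous argument, applied to the second pencil, gives the last assertion.
\end{proof}

The next lemma is the reason for blowing up a point.

\begin{lemma}\label{eichler}
For every vanishing pair $(\delta,\delta')$, the group $G$ contains
$$\mathsf E_{\delta,\delta'}:x\mapsto x+\langle x,\delta\rangle\delta'+\langle x,\delta'\rangle\delta.$$
\end{lemma}
\begin{proof}
Take a member $E+C'$ of $\mathbf P$, where $C'\in|L_0-3E|$ is smooth and transverse to $E$. It has three nodes. Lift them to a single copy of $E$ in each $Y_j$. With suitable signs, the resulting cycles satisfy $\delta_3=\delta_1+\delta_2$.

Any two of them form a vanishing pair. Indeed, the triples $(C,y_1,y_2)$ with $C$ singular at distinct points $y_1,y_2\neq o$ are locally defined by six equations. So each component of this locus has dimension at least $\dim\mathbf P-2$. If exactly one $y_i$ lies on $E$, there are three parameters and six independent conditions. If both do, there are two parameters and five conditions. These loci have dimension $\dim\mathbf P-3$, so they lie in the closure of the locus where $y_1,y_2\in Y^0$.

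Hence $G$ contains $\mathsf T_{\delta_3}\mathsf T_{\delta_1}^{-1}\mathsf T_{\delta_2}^{-1}=\mathsf E_{\delta_1,\delta_2}$. We conclude by transitivity.
\end{proof}

\subsection{The monodromy group}
\begin{theorem}
The group $G$ contains $\mathcal E$. Hence $(*)$ holds.
\end{theorem}
\begin{proof}
The vanishing cycles span $V_0$, which has corank $2n$ in $H_1(\pi)$. So two of them have odd intersection number. By transitivity, for each vanishing cycle $\delta$ there is a unit multiple $u$ of a vanishing cycle with $\langle u,\delta\rangle=1$. The elements of $\mathcal U_\delta$ are exactly the maps
\begin{equation}\label{heis}
u\mapsto u+v,\qquad x\mapsto x+\langle x,v\rangle\delta\quad(x\in\delta^\perp),
\end{equation}
where $v\in\delta^\perp$ and $u+v$ is isotropic. Taking the class of $v$ defines a homomorphism $\mathcal U_\delta\to\delta^\perp/R\delta$. By Lemmas \ref{van} and \ref{eichler}, its restriction to $G\cap\mathcal U_\delta$ is surjective.

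Its kernel consists of the maps $x\mapsto x+r\langle x,\delta\rangle\delta$ with $r=\bar r$. Powers of $\mathsf T_\delta$ give all $r\in\Z_2$. The commutator of two elements with parameters $v,v'$ gives $r=\langle v',v\rangle+\overline{\langle v',v\rangle}$. Since $g>2n+1$, the form on $\delta^\perp$ takes unit values. So we obtain all $r=a+\bar a$ with $a\in R$.

Every $r=\bar r$ is a sum of elements of these two kinds. Indeed, in the image of $r$ in $\Z_2[T/2^j]$, each element of order $2$ has an even coefficient, because inversion acts freely on its preimages in $T/2^{j+1}$. This gives the assertion at each finite level, and compactness gives it in $R$. Therefore $\mathcal U_\delta\subset G$.

Let $w$ be any admissible vector. As the vanishing cycles generate $V_\infty$, one of them, say $\delta$, pairs with $w$ to a unit. The group $\mathcal U_w$ depends only on $Rw$, so we may assume $\langle w,\delta\rangle=1$. By \eqref{heis} with $v=w-u$, some element of $\mathcal U_\delta$ sends $u$ to $w$. It conjugates $\mathcal U_u\subset G$ to $\mathcal U_w$. Hence $\mathcal U_w\subset G$.
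\end{proof}

\begin{thebibliography}{99}
\bibitem{AK1} A. Altman, S. Kleiman, \emph{Foundations of the theory of Fano schemes}, Compositio Math. 34 (1977).
\bibitem{AK2} A. Altman, S. Kleiman, \emph{Bertini theorems for hypersurface sections containing a subscheme}, Comm. Algebra 7 (1979).
\bibitem{ACP} A. Auel, J.-L. Colliot-Th\'el\`ene, R. Parimala, \emph{Universal unramified cohomology of cubic fourfolds containing a plane}, in Brauer groups and obstruction problems, Progr. Math. 320 (2017).
\bibitem{BS} I. Banerjee, N. Salter, \emph{Monodromy and vanishing cycles for sufficiently ample linear systems on simply connected surfaces}, arXiv:2512.04018.
\bibitem{BMS} H. Bass, J. Milnor, J.-P. Serre, \emph{Solution of the congruence subgroup problem for $SL_n$ $(n\geq3)$ and $Sp_{2n}$ $(n\geq2)$}, Publ. Math. IH\'ES 33 (1967).
\bibitem{Bea} A. Beauville, \emph{Vari\'et\'es de Prym et jacobiennes interm\'ediaires}, Ann. Sci. \'Ecole Norm. Sup. 10 (1977).
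\bibitem{BF} T. Beckmann, O. de Gaay Fortman, \emph{Integral Fourier transforms and the integral Hodge conjecture for one-cycles on abelian varieties}, arXiv:2202.05230.
\bibitem{CT} J.-L. Colliot-Th\'el\`ene, \emph{$CH_0$-trivialit\'e universelle d'hypersurfaces cubiques presque diagonales}, Algebr. Geom. 4 (2017).
\bibitem{SGA7} P. Deligne, N. Katz, \emph{Groupes de monodromie en g\'eom\'etrie alg\'ebrique (SGA 7 II)}, Lecture Notes in Math. 340 (1973).
\bibitem{EFS} P. Engel, O. de Gaay Fortman, S. Schreieder, \emph{Matroids and the integral Hodge conjecture for abelian varieties}, arXiv:2507.15704.
\bibitem{HM} R. Hain, M. Matsumoto, \emph{Galois actions on fundamental groups of curves and the cycle $C-C^-$}, arXiv:math/0306037.
\bibitem{Has} B. Hassett, \emph{Cubic fourfolds, K3 surfaces, and rationality questions}, in Lecture Notes in Math. 2172 (2016).
\bibitem{Jan} W. Janssen, \emph{Skew-symmetric vanishing lattices and their monodromy groups}, Math. Ann. 266 (1983).
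\bibitem{J1} D. Johnson, \emph{An abelian quotient of the mapping class group $\mathcal I_g$}, Math. Ann. 249 (1980); \emph{A survey of the Torelli group}, Contemp. Math. 20 (1983).
\bibitem{J2} D. Johnson, \emph{The structure of the Torelli group II}, Topology 24 (1985).
\bibitem{May} J. P. May, \emph{A general algebraic approach to Steenrod operations}, in Lecture Notes in Math. 168 (1970).
\bibitem{Mbo} R. Mboro, \emph{On the universal $\CH_0$ group of cubic threefolds in positive characteristic}, arXiv:1602.06767.
\bibitem{Mum} D. Mumford, \emph{Theta characteristics of an algebraic curve}, Ann. Sci. \'Ecole Norm. Sup. 4 (1971); \emph{Prym varieties I}, in Contributions to analysis (1974).
\bibitem{Mur} J. P. Murre, \emph{Algebraic equivalence modulo rational equivalence on a cubic threefold}, Compositio Math. 25 (1972).
\bibitem{SS1} F. Scavia, F. Suzuki, \emph{On direct summands of products of Jacobians over arbitrary fields}, arXiv:2507.09821.
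\bibitem{SS2} F. Scavia, F. Suzuki, \emph{Vanishing of degree $3$ unramified cohomology over finite fields}, arXiv:2609.36188.
\bibitem{Sch} C. Schoen, \emph{An integral analog of the Tate conjecture for one dimensional cycles on varieties over finite fields}, Math. Ann. 311 (1998).
\bibitem{T1} J. Tate, \emph{Endomorphisms of abelian varieties over finite fields}, Invent. Math. 2 (1966).
\bibitem{T2} J. Tate, \emph{Conjectures on algebraic cycles in $\ell$-adic cohomology}, in Motives, Proc. Sympos. Pure Math. 55 (1994).
\bibitem{TX} Z. Tian, Z. Xu, \emph{Integral Tate conjecture for one-cycles and local-global principle for rationally connected varieties}, arXiv:2612.03876.
\bibitem{TZ} Y. Tschinkel, Z. Zhang, \emph{Universal torsors over quartic del Pezzo surfaces and stable rationality}, arXiv:2608.20029.
\bibitem{Voi} C. Voisin, \emph{On the universal $\CH_0$ group of cubic hypersurfaces}, J. Eur. Math. Soc. 19 (2017).
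\bibitem{YYZ} S. Yang, X. Yu, Z. Zhu, \emph{Nonrational varieties with unirational parametrizations of coprime degrees}, arXiv:2508.03623.
\end{thebibliography}
\end{document}
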